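\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs,enumitem,geometry}
\setenumerate{label={\rm(\alph{*})}}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\nbh}{\mathcal{N}}
\newcommand{\bv}{\operatorname{BV}}
\newcommand{\bd}{\operatorname{BD}}
\newcommand{\sobo}{\operatorname{W}}
\newcommand{\lebe}{\operatorname{L}}
\newcommand{\hold}{\operatorname{C}}
\newcommand{\locc}{\operatorname{loc}}
\newcommand{\dista}{\operatorname{dist}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\dif}{\,\mathrm{d}}

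\begin{document}
\title[Quasiconvex functionals on BV]{SOBOLEV REGULARITY AND SINGULAR SETS FOR QUASICONVEX FUNCTIONALS ON BV}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For strongly quasiconvex integrals of linear growth we show that the singular set of a minimiser has Hausdorff dimension strictly below $n$. If the integrand is also $\mu$-elliptic in rank-one directions with $\mu$ close to $1$, then minimisers belong to $\sobo^{1,q}$ for some $q>1$ and attain their Dirichlet data. At linear growth, results of either kind have so far required convexity. Besides the natural bound on second derivatives, we impose one condition near the rank-one cone at infinity. It holds automatically if the homogeneous extension of the integrand is of class $\hold^{2}$ there.
\end{abstract}
\maketitle

\section{Introduction}
Let $n,N\geq2$, let $\Omega\subset\R^{n}$ be a bounded Lipschitz domain and write $\M:=\R^{N\times n}$. This paper deals with variational integrals
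\begin{align}\label{eq:main}
\mathfrak{F}[u]:=\int_{\Omega}F(Du)\dif x,\qquad u\colon\Omega\to\R^{N},
\end{align}
whose integrand grows linearly and is quasiconvex, but need not be convex. With the area integrand $E(z):=\sqrt{1+|z|^{2}}$ and constants $0<\ell\leq\Lambda$, we assume that $F\in\hold^{2}(\M)$ and
\begin{align}
&|F'(z)|\leq\Lambda,\qquad |F''(z)|\leq\Lambda/E(z)\qquad\text{for all }z\in\M,\tag{F1}\label{F1}\\
&F-\ell E\ \text{is quasiconvex}.\tag{F2}\label{F2}
\end{align}
Recall that $H$ is \emph{quasiconvex} if $\fint_{B}H(A+D\psi)\dif x\geq H(A)$ for all $A\in\M$, all balls $B$ and all $\psi\in\hold_{c}^{\infty}(B;\R^{N})$. Such a function is convex along lines with direction in the cone $\cone$ of matrices of rank at most one.

Minimising sequences for \eqref{eq:main} are bounded only in $\sobo^{1,1}$, and so minimisers are found in $\bv$. \textsc{Gmeineder \& Kristensen} \cite{GK2} proved that they are regular outside a relatively closed Lebesgue null set. This leaves two questions open. The first is whether ellipticity can rule out the singular part of $Du$, so that \eqref{eq:main} can be minimised in a Sobolev space. The second is whether the singular set has dimension less than $n$. We answer both in the affirmative for the integrands described in Section~\ref{sec:integrands}.

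\subsection{Generalised Minimisers}
For a Lipschitz function $f\colon\M\to\R$ put $f^{\infty}(z):=\limsup_{t\to\infty}f(tz)/t$. If $u\in\bv_{\locc}$ has derivative $Du=\nabla u\,\mathscr{L}^{n}+D^{s}u$, we define the measure
\begin{align*}
f(Du):=f(\nabla u)\,\mathscr{L}^{n}+f^{\infty}\Big(\frac{\mathrm{d}D^{s}u}{\mathrm{d}|D^{s}u|}\Big)|D^{s}u|.
\end{align*}
A map $u\in\bv_{\locc}(\Omega;\R^{N})$ is a \emph{local minimiser} if $\int_{U}F(Du)\leq\int_{U}F(Dv)$ whenever $U\Subset\Omega$ is open and $v-u\in\bv$ has compact support in $U$.

Now let $u_{0}\in\sobo^{1,1}(\R^{n};\R^{N})$ have compact support. A \emph{generalised minimiser with datum $u_{0}$} minimises $\int_{\overline{\Omega}}F(Dv)$ among all $v\in\bv(\R^{n};\R^{N})$ with $v=u_{0}$ outside $\Omega$. It may jump across $\partial\Omega$, and so need not attain the datum. Under \eqref{F1} and \eqref{F2}, generalised minimisers exist by the direct method, see \cite{KR,GK2}.

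\subsection{The Integrands}\label{sec:integrands}
The ellipticity of $E$ degenerates in the radial direction at infinity. We shall see that this matters only where the radial direction is almost of rank one. Accordingly, put
\begin{align*}
\vartheta(z):=\frac{1+\dista(z,\cone)}{E(z)},\qquad\nbh_{\kappa}:=\{z\in\M\colon\vartheta(z)<\kappa\}.
\end{align*}
Thus $\nbh_{\kappa}$ is the far end of a thin conical neighbourhood of $\cone$. Our third hypothesis is that, for some $0<\kappa\leq1$, however small, $H:=F-\ell E$ satisfies
\begin{align}\tag{F3}\label{F3}
H(z)\geq H(A)+\langle H'(A),z-A\rangle\qquad\text{for all }A\in\nbh_{\kappa},\ z\in\M.
\end{align}
In the presence of \eqref{F2}, this follows from smoothness at infinity.

\begin{proposition}\label{prop:auto}
Let $F$ satisfy \eqref{F1} and \eqref{F2}. Each of the following conditions implies \eqref{F3}, after diminishing $\ell$ and $\kappa$.
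\begin{enumerate}
\item $F''\geq\ell E''$ on $\nbh_{\kappa}$ for some $\kappa>0$.
\item The function $\widetilde{F}(t,z):=tF(z/t)$, $t>0$, is of class $\hold^{2}$ up to $\{t=0\}$ near each point $(0,e)$ with $e\in\cone\setminus\{0\}$.
\end{enumerate}
\end{proposition}

Part (b) is a smooth relative of the theorem of \textsc{Kirchheim \& Kristensen} \cite{KK} that $1$-homogeneous rank-one convex functions are convex at rank-one matrices. Our integrands may well be non-convex outside every compact set, see Section~\ref{sec:examples}.

For Sobolev regularity we also use the Legendre--Hadamard form of $\mu$-ellipticity. This asks that, for some $\lambda>0$,
\begin{align}\tag{LH$_{\mu}$}\label{LH}
\langle F''(z)e,e\rangle\geq\lambda E(z)^{-\mu}|e|^{2}\qquad\text{for all }z\in\M,\ e\in\cone.
\end{align}
An integrand satisfying \eqref{F1} and this lower bound for \emph{all} $e\in\M$ is called \emph{convex $\mu$-elliptic}.

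\subsection{Background and Main Results}
\subsubsection{Contextualisation}
For convex $\mu$-elliptic integrands, Sobolev regularity goes back to \textsc{Bildhauer} \cite{Bild} and \textsc{Beck \& Schmidt} \cite{BS}. Recent developments are in \cite{BGS,Gm26}, dimension bounds in \cite{FPS,BGS}, and the attainment of boundary values for radial integrands in \cite{BBM}. These works rely on convexity, mostly through the differentiated Euler--Lagrange system.

For quasiconvex integrands of superlinear growth, partial regularity is due to \textsc{Evans} \cite{Evans}, and higher integrability follows from Gehring's lemma. \textsc{Kristensen \& Mingione} \cite{KM} bounded the dimension of the singular set of Lipschitz minimisers by combining Caccioppoli inequalities with Dorronsoro-type square functions. The Lipschitz assumption has recently been removed by \textsc{De Filippis, Kristensen, Mingione \& Strong} \cite{DKMS}.

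At linear growth, the quasiconvex theory \cite{GK2,Gm21,ILR} yields partial regularity but, to our knowledge, neither higher integrability nor a dimension bound. There are two obstructions. As observed in \cite{GK2}, the Caccioppoli inequality no longer leads to a reverse H\"older inequality. Moreover, the ellipticity ratio at $z$ is unbounded as $|z|\to\infty$, so any gain that depends on this ratio disappears where the gradient is large.

\subsubsection{Sobolev regularity}
Both theorems involve an exponent
\begin{align*}
\theta=\theta\big(n,N,\Lambda/(\ell\kappa^{2})\big)\in(0,1),
\end{align*}
defined in \eqref{eq:theta}. It depends on neither $\lambda$ nor $\mu$.

\begin{theorem}\label{thm:sobolev}
Let $F$ satisfy \eqref{F1}--\eqref{F3} and \eqref{LH} with $1<\mu<1+\frac{\theta}{n}$, and let $1\leq q<\frac{n}{n\mu-\theta}$.
\begin{enumerate}
\item Every local minimiser belongs to $\sobo_{\locc}^{1,q}(\Omega;\R^{N})$.
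\item If $u_{0}\in\sobo^{2,1}(\R^{n};\R^{N})$ has compact support, then every generalised minimiser with datum $u_{0}$ belongs to $u_{0}+\sobo_{0}^{1,q}(\Omega;\R^{N})$. In particular, $\mathfrak{F}$ attains its infimum over $u_{0}+\sobo_{0}^{1,1}(\Omega;\R^{N})$.
\end{enumerate}
\end{theorem}

The restriction on $\mu$ is met, whatever the structure constants, if the lower bound in \eqref{LH} holds with $E^{-1}\log^{-2}(1+E)$ in place of $E^{-\mu}$.

\subsubsection{The singular set}
Let $\Sigma_{u}$ be the set of points of $\Omega$ that have no neighbourhood on which $u$ is of class $\hold^{2}$. The second result does not need \eqref{LH}.

\begin{theorem}\label{thm:dim}
Let $F\in\hold_{\locc}^{2,1}(\M)$ satisfy \eqref{F1}--\eqref{F3}. Then every local minimiser $u$ satisfies
\begin{align*}
\dim_{\mathcal{H}}(\Sigma_{u})\leq n-\theta/2.
\end{align*}
\end{theorem}

For integrands that are smooth at infinity, both theorems take a simpler form.

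\begin{corollary}\label{cor:smooth}
Suppose that $F-\ell E$ is quasiconvex for some $\ell>0$ and that $\widetilde{F}$ is of class $\hold^{2}$ on $([0,\infty)\times\M)\setminus\{(0,0)\}$. Then there is $\theta=\theta(F)>0$ with the following properties.
\begin{enumerate}
\item If $F\in\hold^{2,1}_{\locc}(\M)$, then $\dim_{\mathcal{H}}(\Sigma_{u})\leq n-\theta/2$ for every local minimiser $u$.
\item The conclusions of Theorem~\ref{thm:sobolev} hold for $F+\Phi$ whenever $\Phi$ is convex $\mu$-elliptic with $1<\mu<1+\theta/n$.
\end{enumerate}
\end{corollary}

We do not know whether \eqref{F3} can be dropped for integrands that are not smooth at infinity. Nor do we claim that $\theta$, or the range of $\mu$, is optimal.

\subsubsection{The method}
We borrow the central idea of \textsc{Gmeineder \& Kristensen} \cite{GK1}. For convex functionals on $\bd$, they replace the unavailable second derivatives by a Nikolski\u{\i} estimate for a $V$-function. A fractional gain is enough to outweigh the ellipticity defect $\mu-1$, and their range $\mu<1+1/n$ corresponds to $\theta=1$ above. They also access fractional smoothness through mean oscillations, following \textsc{Dorronsoro} \cite{Doro}.

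To reach such an estimate without convexity, we compare $u$ with its averages and measure oscillation by the gap in Jensen's inequality for $E$. On a ball where the mean of $Du$ lies in $\nbh_{\kappa}$, condition \eqref{F3} gives Jensen's inequality for $H$. On every other ball, the radial oscillation of $Du$ is tied to the angular one, much as a full gradient is tied to its symmetric part. We prove the corresponding Korn-type inequality, which escapes Ornstein's non-inequality because of a sign. Quasiconvexity then gives Jensen's inequality for $H$ up to errors that are small or telescope over the scales, with constants independent of the size of $Du$.

\subsection{Organisation of the Paper}
Section~\ref{sec:setup} contains notation and background. The Korn-type inequality is proved in Section~\ref{sec:korn}. Section~\ref{sec:decay} establishes the fractional estimate and deduces the main results. The appendix contains examples and the proofs of two auxiliary statements, including Proposition~\ref{prop:auto}.

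\section{Setup}\label{sec:setup}
\subsection{General Notation}
Balls $B=B(x,r)$ are open, and $tB:=B(x,tr)$. The mean of a function or measure $w$ over $B$ is $(w)_{B}=\fint_{B}w$, and $S_{r}w(x):=(w)_{B(x,r)}$. For $u\in\bv_{\locc}$, the map $S_{r}u$ is locally Lipschitz and $DS_{r}u=S_{r}Du$ almost everywhere.

Constants $c$, and those implicit in $\sim$, depend only on $n$ and $N$. Constants $C$ may also depend on the integrand, on the map $u$ and on other fixed data. They never depend on the centre or radius of the ball under consideration.

\subsection{Functionals on $\bv$}\label{sec:bv}
By Alberti's theorem \cite{Alberti}, the polar of $D^{s}u$ takes values in $\cone$. If $f$ is Lipschitz and quasiconvex, the upper limit defining $f^{\infty}$ is a limit on $\cone$. Hence $f\mapsto f(Du)$ is linear and order preserving on the span of such integrands.

For such $f$, the functional $\int_{B}f(Du)$ is continuous under area-strict convergence, that is, when $u_{k}\to u$ in $\lebe^{1}(B)$ and $\int_{B}E(Du_{k})\to\int_{B}E(Du)$; see \cite{KR,GK2}. Dilation and mollification show that $\hold^{\infty}(\overline{B})$ is dense in $\bv(B)$ in this sense, and the means $(Du_{k})_{B}$ then converge too. Mollification also shows that, for Lipschitz quasiconvex $H$,
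\begin{align}\label{eq:qcbv}
\fint_{B}H(A+D\psi)\geq H(A)\qquad\text{for all }\psi\in\bv(B;\R^{N})\text{ with compact support in }B.
\end{align}
We use partial regularity in the following form.

\begin{lemma}[{\cite[Thm.~1.1]{GK2}}]\label{lem:epsreg}
Let $F\in\hold^{2,1}_{\locc}(\M)$ have linear growth and satisfy \eqref{F2}. Let $u$ be a local minimiser and $B_{k}=B(x,r_{k})$, where $x\in\Omega$ and $r_{k}\searrow0$. If $(Du)_{B_{k}}$ stays bounded and $\fint_{B_{k}}|Du-(Du)_{B_{k}}|\to0$, then $x\notin\Sigma_{u}$.
\end{lemma}

\subsection{$V$-function Estimates}
For $M>0$ and $t\geq0$ put $\phi_{M}(t):=t^{2}/(M+t)$. This function is convex and increasing in $t$, and $1$-Lipschitz in each of $t$ and $M$. It satisfies
\begin{align*}
\phi_{M}(st)\leq\max\{s,s^{2}\}\phi_{M}(t),\qquad\phi_{M}(s+t)\leq2\phi_{M}(s)+2\phi_{M}(t).
\end{align*}
For $z,A\in\M$ and $f\in\hold^{1}(\M)$ define
\begin{align*}
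d(z,A)&:=\phi_{E(A)}(|z-A|),&V(z)&:=E(z)^{-1/2}z,\\
f_{A}(z)&:=f(z)-f(A)-\langle f'(A),z-A\rangle,&\nu(z)&:=E(z)^{-1}(1,z).
\end{align*}
Writing the unit vector $\nu(z)$ as $(\nu_{0},\nu')$, we have $\vartheta(z)=\nu_{0}+\dista(\nu',\cone)$. Hence $\vartheta\leq\sqrt{2}$ and $|\vartheta(z)-\vartheta(A)|\leq\sqrt{2}\,|\nu(z)-\nu(A)|$.

\begin{lemma}\label{lem:V}
Let $z,A,A'\in\M$ and $M:=E(A)$.
\begin{enumerate}
\item $d(z,A)\sim|V(z)-V(A)|^{2}$. Thus $d(z,A)\sim d(A,z)$ and $d(z,A)\leq c\,d(z,A')+c\,d(A',A)$.
\item If $f$ satisfies \eqref{F1}, then $|f_{A}(z)|\leq6\Lambda\,d(z,A)$.
\item $E_{A}(z)=\frac12E(z)|\nu(z)-\nu(A)|^{2}$.
\item There is $e\in\cone$ with $|e|=1$ and $|A-Me|\leq2\vartheta(A)M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both quantities in (a) are comparable to $|z-A|^{2}/(E(z)+E(A))$; for $V$ this is \cite[Lem.~2.2]{AF}. For (b), Taylor's formula gives $|f_{A}(z)|\leq\Lambda|z-A|^{2}/M$ if $|z-A|\leq M/2$, and otherwise we use $|f_{A}(z)|\leq2\Lambda|z-A|$. Both sides of (c) equal $E(z)-(1+\langle A,z\rangle)/M$. For (d), let $ae$, with $a\geq0$ and $|e|=1$, be a point of $\cone$ nearest to $A$, and note that $|M-a|\leq1+\dista(A,\cone)$.
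\end{proof}

\subsection{Two Excess Quantities}
For $u\in\bv(B;\R^{N})$ and $A:=(Du)_{B}$ we put
\begin{align*}
J_{f}(B):=\fint_{B}f(Du)-f(A)=\fint_{B}f_{A}(Du),\qquad J:=J_{E},\qquad I(B):=\fint_{B}d(Du,A).
\end{align*}
If $B=B(x,r)$, we write $J_{f}(x,r)$, $J(x,r)$ and $I(x,r)$. The singular part of $d(Du,A)$ is $|D^{s}u|$. By contrast, $J$ is insensitive to large gradients that all point in one direction. For every $A_{0}\in\M$,
\begin{align}\label{eq:pyth}
\fint_{B}E_{A_{0}}(Du)=J(B)+E_{A_{0}}(A).
\end{align}
Applying this identity on a ball $B'\subset B$ and using $E_{A}\geq0$, we obtain
\begin{align}\label{eq:mono}
J(B')+E_{A}\big((Du)_{B'}\big)\leq\frac{|B|}{|B'|}J(B).
\end{align}

\section{A Korn-type Inequality for the Area Excess}\label{sec:korn}
The aim of this section is to bound $I$ by $J$ with a constant that stays bounded at infinity, as long as one keeps away from $\cone$. No minimality is involved.

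\begin{theorem}\label{thm:korn}
For every ball $B$, every $u\in\bv(B;\R^{N})$ and every $A\in\M$,
\begin{align}\label{eq:korn}
I(B)\leq\frac{c}{\vartheta(A)^{2}}\fint_{B}E_{A}(Du).
\end{align}
In particular, $\vartheta((Du)_{B})^{2}\,I(B)\leq c\,J(B)$.
\end{theorem}

The proof rests on a scalar estimate.

\begin{lemma}\label{lem:sign}
Let $B$ be the unit ball. Suppose that $\omega\in\lebe^{2}(B)$ and $G\in\lebe^{2}(B;\R^{n\times n})$ satisfy $\nabla\omega=\di G$ in $B$. If $\omega\geq0$ and $m:=(\omega)_{B}>0$, then
\begin{align*}
\int_{B}\phi_{m}(|\omega-m|)\dif x\leq c\int_{B}\phi_{m}(|G|)\dif x.
\end{align*}
\end{lemma}

\begin{remark}
The sign condition cannot be omitted. For $v\in\hold_{c}^{\infty}(B;\R^{2})$ in the plane, $\nabla\operatorname{curl}v=\di G$ with $|G|$ controlled by the symmetric gradient of $v$. Taking $\omega=1+t\operatorname{curl}v$ and $t\to\infty$ would give Korn's inequality in $\lebe^{1}$, which is false \cite{Ornstein}. The idea of upgrading a weak-type bound by positivity appears in \textsc{De Philippis \& Rindler} \cite{DR}; see \cite{Mueller,GRS} for related estimates.
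\end{remark}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
Since $\phi_{m}(t)=m\phi_{1}(t/m)$, we may take $m=1$. Put $X:=\int_{B}\phi_{1}(|G|)\dif x$ and extend $G$ by zero.

\emph{Step 1. Bogovski\u{\i}'s operator.} Fix a radial $\varrho\in\hold_{c}^{\infty}(B)$ with integral one. For $x\in\R^{n}$ let
\begin{align*}
\mathcal{B}h(x):=\int_{B}k(x,y)h(y)\dif y,\qquad k(x,y):=\frac{x-y}{|x-y|^{n}}\int_{|x-y|}^{\infty}\varrho\Big(y+t\frac{x-y}{|x-y|}\Big)t^{n-1}\dif t.
\end{align*}
Then $\mathcal{B}h$ vanishes outside $B$, the operator $\mathcal{B}\colon\lebe^{2}(B)\to\sobo_{0}^{1,2}(B;\R^{n})$ is bounded, and $\di\mathcal{B}h=h-\varrho\int_{B}h$; see \cite{CM}. Differentiating the formula gives
\begin{align}\label{eq:kernel}
|D_{x}^{2}k(x,y)|\leq c|x-y|^{-n-1}\qquad\text{for }y\in B,\ x\neq y.
\end{align}
The field $\mathcal{B}1$ is radial, and so it equals $x\int_{0}^{1}(1-|B|\varrho(tx))t^{n-1}\dif t$ in $B$. In particular, it is Lipschitz on $\R^{n}$. Define a bounded operator $T\colon\lebe^{2}(\R^{n};\R^{n\times n})\to\lebe^{2}(B)$ by
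\begin{align*}
\int_{B}(Tg)h\dif x=\int_{\R^{n}}\big\langle g,D\mathcal{B}(h-(h)_{B})\big\rangle\dif x,\qquad h\in\lebe^{2}(B).
\end{align*}
Every $Tg$ has mean zero, and the equation for $\omega$ says that $TG=\omega-1$.

\emph{Step 2. Decomposition.} We have $\int_{\{|G|\leq1\}}|G|^{2}\leq2X$ and $\int_{\{|G|>1\}}|G|\leq2X$. Apply the Calder\'on--Zygmund decomposition at height one to $G\mathbf{1}_{\{|G|>1\}}$. This gives disjoint cubes $Q_{i}$ and a splitting $G=g+b$, where $b\in\lebe^{2}$ vanishes outside $\bigcup Q_{i}$, has mean zero on each $Q_{i}$, and
\begin{align*}
\|g\|_{\lebe^{2}}^{2}+\|b\|_{\lebe^{1}}+\sum_{i}|Q_{i}|\leq cX.
\end{align*}
Put $O:=B\cap\bigcup2Q_{i}$, and let $h$ vanish on $O$ and satisfy $|h|\leq1$. By \eqref{eq:kernel}, the oscillation of $D\mathcal{B}h$ on each $Q_{i}$ is at most $c$. Since $D\mathcal{B}1$ is bounded, we get $|\int_{B}(Tb)h|\leq c\|b\|_{\lebe^{1}}$. Hence $\int_{B\setminus O}|Tb|\leq cX$.

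\emph{Step 3. The sign.} From $\omega\geq0$ we infer $(Tb)^{-}\leq1+|Tg|$. Therefore
\begin{align*}
\int_{O}(Tb)^{-}\dif x\leq|O|+|O|^{1/2}\|Tg\|_{\lebe^{2}}\leq cX.
\end{align*}
As $Tb$ has mean zero, $\int_{B}|Tb|=2\int_{B}(Tb)^{-}\leq cX$. The claim follows from $\phi_{1}(|\omega-1|)\leq2|Tg|^{2}+2|Tb|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:korn}]
By scaling and Section~\ref{sec:bv}, we may assume that $B$ is the unit ball and $u\in\hold^{\infty}(\overline{B})$. Write $\vartheta=\vartheta(A)$ and $\nu(A)=(\nu_{0},\nu')$, and put
\begin{align*}
\omega:=E(Du),\quad m:=(\omega)_{B},\quad\gamma:=\fint_{B}E_{A}(Du),\quad Y=(Y_{0},Y'):=(1,Du)-\omega\,\nu(A).
\end{align*}
By Lemma~\ref{lem:V}(c), $|Y|^{2}=2\omega E_{A}(Du)$.

\emph{Step 1. An equation for $\omega$.} The first entry of $(1,Du)$ is constant and the second is curl-free. Hence, for all $i,j,k$,
\begin{align}\label{eq:curl}
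\nu_{0}\nabla\omega=-\nabla Y_{0},\qquad\nu'_{ik}\partial_{j}\omega-\nu'_{ij}\partial_{k}\omega=\partial_{k}Y'_{ij}-\partial_{j}Y'_{ik}.
\end{align}
The left-hand sides form the vector $\mathcal{L}\nabla\omega$, where $\mathcal{L}\xi:=(\nu_{0}\xi,(\nu'_{ik}\xi_{j}-\nu'_{ij}\xi_{k})_{ijk})$. For $|\xi|=1$,
\begin{align*}
|\mathcal{L}\xi|^{2}=\nu_{0}^{2}+2|\nu'-(\nu'\xi)\otimes\xi|^{2}\geq\nu_{0}^{2}+\dista(\nu',\cone)^{2}\geq\vartheta^{2}/2.
\end{align*}
So $\mathcal{L}$ has a left inverse of norm at most $\sqrt{2}/\vartheta$. Applying it to \eqref{eq:curl} yields $\nabla\omega=\di G$ with $|G|\leq cg$, where $g:=|Y|/\vartheta$.

\emph{Step 2. Absorption.} For $0<\varepsilon\leq\frac12$ we have, pointwise,
\begin{align*}
\phi_{m}(g)\leq\varepsilon\phi_{m}(|\omega-m|)+\frac{g^{2}}{\varepsilon\omega}.
\end{align*}
Indeed, if $\omega\leq2m$, then $\phi_{m}(g)\leq2g^{2}/\omega$. If $\omega>2m$, then $\phi_{m}(g)\leq g\leq\varepsilon\omega/4+g^{2}/(\varepsilon\omega)$ and $\omega/4\leq\phi_{m}(\omega-m)$. We combine this with Lemma~\ref{lem:sign} and choose $\varepsilon$ small. Since $g^{2}/\omega=2\vartheta^{-2}E_{A}(Du)$, the result is
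\begin{align*}
\fint_{B}\big(\phi_{m}(|\omega-m|)+\phi_{m}(g)\big)\dif x\leq c\,\vartheta^{-2}\gamma.
\end{align*}
Now $|Du-m\nu'|\leq|\omega-m|+\sqrt{2}g$. With $A':=(Du)_{B}$, Jensen's inequality thus gives
\begin{align*}
\fint_{B}\phi_{m}(|Du-A'|)\dif x\leq c\,\vartheta^{-2}\gamma.
\end{align*}
If $E(A')\geq m/2$, this implies \eqref{eq:korn}. Otherwise \eqref{eq:pyth} gives $m/2\leq m-E(A')=J(B)\leq\gamma$, and then $I(B)\leq2m\leq4\gamma$. This completes the proof.
\end{proof}

\section{Fractional Estimates}\label{sec:decay}
Throughout this section $F$ satisfies \eqref{F1}--\eqref{F3} and $H=F-\ell E$. We consider a map $u\in\bv_{\locc}(U;\R^{N})$ on an open set $U$ and a Lipschitz function $\zeta\geq0$ with compact support in $U$. Minimality enters only through the inequality
\begin{align}\label{eq:compare}
\int\zeta(x)J_{F}(x,r)\dif x\leq Cr\qquad\text{for all small }r>0.
\end{align}

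\subsection{Comparison with Averages}
Averaged competitors are familiar from convex problems \cite{CKP}, as is the use of shifts transversal to the boundary \cite{Savare,Koch}.

\begin{lemma}\label{lem:compare}
Inequality \eqref{eq:compare} holds in each of the following cases.
\begin{enumerate}
\item $U=\Omega$, $u$ is a local minimiser, and $\zeta(x)=\min\{1,(2-|x-x_{0}|/R_{0})^{+}\}$ with $B(x_{0},3R_{0})\Subset\Omega$.
\item $U=\R^{n}$, $u$ is a generalised minimiser with compactly supported datum $u_{0}\in\sobo^{2,1}$, and $\zeta=1$ near the support of $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Ad (a). Replace $u$ by $S_{r}u$ inside $B_{s}:=B(x_{0},s)$. For almost every $s\in(R_{0},2R_{0})$, minimality gives
\begin{align*}
\int_{B_{s}}F(Du)\leq\int_{B_{s}}F(S_{r}Du)\dif x+\Lambda\int_{\partial B_{s}}|u-S_{r}u|\dif\mathcal{H}^{n-1}.
\end{align*}
Averaging over $s$ and using $\|u-S_{r}u\|_{\lebe^{1}(B_{2R_{0}})}\leq Cr$, we obtain $\int\zeta F(Du)\leq\int\zeta F(S_{r}Du)+Cr$. By Fubini's theorem, the left-hand side of \eqref{eq:compare} equals $\int(S_{r}\zeta)F(Du)-\int\zeta F(S_{r}Du)$. The claim follows since $|S_{r}\zeta-\zeta|\leq Cr$.

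Ad (b). We may assume $F(0)=0$. Write $\mathcal{F}[v]:=\int_{\R^{n}}F(Dv)$. For small $r$, the left-hand side of \eqref{eq:compare} is $\mathcal{F}[u]-\mathcal{F}[S_{r}u]$. Take $\Xi$ from Lemma~\ref{lem:field} and consider the diffeomorphism $\Psi:=\operatorname{id}+r\Xi$. The map $(S_{r}(u-u_{0}))\circ\Psi$ vanishes outside $\Omega$. Hence
\begin{align*}
v:=(S_{r}u)\circ\Psi+\big(u_{0}-(S_{r}u_{0})\circ\Psi\big)
\end{align*}
is a competitor. The gradient of the term in brackets has $\lebe^{1}$-norm at most $Cr$, because $u_{0}\in\sobo^{2,1}$. Moreover, $|F(zD\Psi)-F(z)\det D\Psi|\leq Cr|z|$ for all $z\in\M$. A change of variables thus gives $\mathcal{F}[u]\leq\mathcal{F}[v]\leq\mathcal{F}[S_{r}u]+Cr$.
\end{proof}

\subsection{A Substitute for Jensen's Inequality}
If $H$ were convex, we would have $\ell J\leq J_{F}$. We now estimate the failure of this inequality. For $B=B(x,r)\Subset U$, $A=(Du)_{B}$ and $0<\sigma\leq\frac14$, put
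\begin{align*}
L_{\sigma}(x,r):=\frac{\mathbf{1}_{\{\vartheta(A)\geq\kappa\}}}{|B|}\int_{B\setminus(1-\sigma)B}d(Du,A),\qquad P_{\sigma}(x,r):=\fint_{(1-\sigma)B}E_{A}(S_{\sigma r}Du)\dif y.
\end{align*}

\begin{lemma}\label{lem:jensen}
Let $0<\delta\leq\frac14$ and $\rho:=\delta^{3}$. On every ball $B(x,r)\Subset U$,
\begin{align*}
\ell J\leq J_{F}+c\Lambda\big(L_{\delta}+\delta^{-2}L_{2\rho}+\kappa^{-2}\delta J+\kappa^{-2}\delta^{-2}P_{\rho}\big).
\end{align*}
\end{lemma}
\begin{proof}
We have $J_{F}-\ell J=\fint_{B}H_{A}(Du)$. If $\vartheta(A)<\kappa$, this is non-negative by \eqref{F3}. So let $\vartheta(A)\geq\kappa$, and write $\phi:=\phi_{E(A)}$ and $B':=(1-\rho)B$. Define $w(y):=u(y)-Ay-b$, where $b$ is chosen so that $S_{\rho r}w$ has mean zero on $B'$.

Pick $\eta\in\hold_{c}^{1}(B';[0,1])$ with $\eta=1$ on $(1-\delta)B$ and $|\nabla\eta|\leq4/(\delta r)$. By \eqref{eq:qcbv}, $\int_{B}H_{A}(A+D(\eta w))\geq0$, and $A+D(\eta w)=Du$ on $(1-\delta)B$. On the remaining layer we apply Lemma~\ref{lem:V}(b) to both $H_{A}(Du)$ and $H_{A}(A+D(\eta w))$. This gives
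\begin{align}\label{eq:cut}
\ell J-J_{F}\leq c\Lambda L_{\delta}+c\Lambda\delta^{-2}\fint_{B'}\phi(|w|/r)\dif y.
\end{align}
We split $w$ into $w-S_{\rho r}w$ and $S_{\rho r}w$.

For $|h|\leq\rho r$ we have $\int_{B'}\phi(|w(y+h)-w(y)|/r)\dif y\leq\rho\int_{B}\phi(|Dw|)$. For smooth $w$ this follows by integrating along segments and using convexity, and in general by approximation. Averaging over $h$ and applying Theorem~\ref{thm:korn}, we get
\begin{align}\label{eq:fine}
\fint_{B'}\phi(|w-S_{\rho r}w|/r)\dif y\leq c\rho I\leq c\kappa^{-2}\rho J.
\end{align}

Next put $v:=S_{\rho r}u$ and $A':=(Dv)_{B'}$, so that $DS_{\rho r}w=Dv-A$. We use the Poincar\'e inequality for the convex function $\phi$, then Lemma~\ref{lem:V}(a), and then Theorem~\ref{thm:korn} for $v$ on $B'$ with the matrix $A$:
\begin{align}\label{eq:coarse}
\fint_{B'}\phi(|S_{\rho r}w|/r)\dif y\leq c\fint_{B'}d(Dv,A')\dif y+c\,d(A',A)\leq c\kappa^{-2}P_{\rho}+c\,d(A',A).
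\end{align}
Finally, $A'-A=|B'|^{-1}\int_{B}\psi\dif Dw$, where $\psi:=S_{\rho r}\mathbf{1}_{B'}$ takes values in $[0,1]$ and equals one on $(1-2\rho)B$. Since $Dw(B)=0$, we may replace $\psi$ by $\psi-1$. Hence
\begin{align*}
|A'-A|\leq|B'|^{-1}|Dw|\big(B\setminus(1-2\rho)B\big),
\end{align*}
and Jensen's inequality gives $d(A',A)\leq cL_{2\rho}$. Inserting this, \eqref{eq:fine} and \eqref{eq:coarse} into \eqref{eq:cut} proves the lemma.
\end{proof}

On average, the layer terms are small and $P_{\sigma}$ telescopes. To state this, let
\begin{align*}
\mathcal{J}(r):=\int\zeta(x)J(x,r)\dif x.
\end{align*}
Since $0\leq J(x,r)\leq\fint_{B(x,r)}E(Du)$, the functions $J(\cdot,r)$ are bounded in $\lebe^{1}_{\locc}(U)$ as $r\searrow0$. In particular, $\mathcal{J}$ is bounded.

\begin{lemma}\label{lem:errors}
Let $0<\sigma\leq\frac14$. For all small $R$ and all $0<\varepsilon<R$,
\begin{align}
\int_{\varepsilon}^{R}\!\!\int\zeta L_{\sigma}(x,r)\dif x\frac{\dif r}{r}&\leq c\kappa^{-2}\sigma\int_{\varepsilon}^{2R}\mathcal{J}(r)\frac{\dif r}{r},\label{eq:layer}\\
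\int_{\varepsilon}^{R}\!\!\int\zeta P_{\sigma}(x,r)\dif x\frac{\dif r}{r}&\leq\int_{\sigma R}^{R}\mathcal{J}(r)\frac{\dif r}{r}+c\sigma\int_{\varepsilon}^{R}\mathcal{J}(r)\frac{\dif r}{r}+CR.\label{eq:tele}
\end{align}
\end{lemma}
\begin{proof}
Ad \eqref{eq:layer}. Fix $B(x,t)\Subset U$ and write $A_{r}:=(Du)_{B(x,r)}$. Let $s\in[t/2,t]$ satisfy $\vartheta(A_{s})\geq\kappa$. For $t/2\leq r\leq s$, Lemma~\ref{lem:V}(a) and Jensen's inequality give
\begin{align*}
d(z,A_{r})\leq c\,d(z,A_{s})+c\,d(A_{r},A_{s})\leq c\,d(z,A_{s})+c\,I(x,s).
\end{align*}
The layer $B(x,r)\setminus B(x,(1-\sigma)r)$ has relative volume at most $n\sigma$. The radii $r$ for which it contains a given point form a set of $\mathrm{d}r/r$-measure at most $2\sigma$. By Fubini's theorem, Theorem~\ref{thm:korn} and \eqref{eq:mono},
\begin{align*}
\int_{t/2}^{s}L_{\sigma}(x,r)\frac{\dif r}{r}\leq c\sigma I(x,s)\leq c\kappa^{-2}\sigma J(x,s)\leq c\kappa^{-2}\sigma J(x,t).
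\end{align*}
As $L_{\sigma}(x,r)=0$ whenever $\vartheta(A_{r})<\kappa$, taking the supremum over admissible $s$ shows that the last bound holds for the integral over $(t/2,t)$. Now multiply by $\zeta(x)$ and integrate with respect to $\mathrm{d}x\,\mathrm{d}t/t$ over $\varepsilon<t<2R$.

Ad \eqref{eq:tele}. Let $B=B(x,r)$ and $A=(Du)_{B}$. By \eqref{eq:pyth},
\begin{align*}
E_{A}(S_{\sigma r}Du(y))=\fint_{B(y,\sigma r)}E_{A}(Du)-J(y,\sigma r).
\end{align*}
We average over $y\in(1-\sigma)B$ and use $E_{A}\geq0$ to find
\begin{align*}
P_{\sigma}(x,r)\leq(1-\sigma)^{-n}J(x,r)-\fint_{(1-\sigma)B}J(y,\sigma r)\dif y.
\end{align*}
Since $|S_{(1-\sigma)r}\zeta-\zeta|\leq Cr$, it follows that $\int\zeta P_{\sigma}\dif x\leq(1+c\sigma)\mathcal{J}(r)-\mathcal{J}(\sigma r)+Cr$. It remains to observe that
\begin{align*}
\int_{\varepsilon}^{R}\big(\mathcal{J}(r)-\mathcal{J}(\sigma r)\big)\frac{\dif r}{r}=\int_{\sigma R}^{R}\mathcal{J}(r)\frac{\dif r}{r}-\int_{\sigma\varepsilon}^{\varepsilon}\mathcal{J}(r)\frac{\dif r}{r},
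\end{align*}
where the last integral is non-negative.
\end{proof}

\subsection{Decay of the Area Excess}
We apply Widman's hole-filling device \cite{Widman} in the scale variable.

\begin{proposition}\label{prop:decay}
If \eqref{eq:compare} holds, then
\begin{align}\label{eq:decay}
\mathcal{J}(r)\leq Cr^{\theta}\qquad\text{for all small }r>0,
\end{align}
where $\theta\in(0,1)$ depends only on $n$, $N$ and $\Gamma:=\Lambda/(\ell\kappa^{2})\geq1$.
\end{proposition}
\begin{proof}
Multiply the inequality of Lemma~\ref{lem:jensen} by $\zeta/\ell$ and integrate. By \eqref{eq:compare}, Lemma~\ref{lem:errors} and $\delta^{-2}\rho=\delta$, there is $c_{0}=c_{0}(n,N)\geq2$ such that
\begin{align*}
\int_{\varepsilon}^{R}\mathcal{J}\frac{\dif r}{r}\leq c_{0}\Gamma\delta\int_{\varepsilon}^{2R}\mathcal{J}\frac{\dif r}{r}+c_{0}\Gamma\delta^{-2}\int_{\rho R}^{R}\mathcal{J}\frac{\dif r}{r}+CR.
\end{align*}
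All these integrals are finite. We fix
\begin{align}\label{eq:theta}
\delta:=\frac{1}{2c_{0}\Gamma},\qquad\rho=\delta^{3},\qquad\theta:=\frac{\log(1+\rho)}{\log(2/\rho)}.
\end{align}
Absorbing half of the left-hand side and letting $\varepsilon\searrow0$, we see that
\begin{align*}
\mathcal{D}(R):=\int_{0}^{R}\mathcal{J}\frac{\dif r}{r}\leq\frac1\rho\int_{\rho R}^{2R}\mathcal{J}\frac{\dif r}{r}+CR<\infty.
\end{align*}
Hence $\rho\,\mathcal{D}(\rho R)\leq\mathcal{D}(2R)-\mathcal{D}(\rho R)+CR$, that is,
\begin{align*}
\mathcal{D}(\rho R)\leq(\rho/2)^{\theta}\,\mathcal{D}(2R)+CR.
\end{align*}
Since $\theta<1$ and $\mathcal{D}$ is non-decreasing, iteration gives $\mathcal{D}(R)\leq CR^{\theta}$. Finally, \eqref{eq:mono} gives $\mathcal{J}(r)\leq2^{n}\mathcal{J}(t)$ for $r\leq t\leq2r$, and so $\mathcal{J}(r)\leq c\,\mathcal{D}(2r)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sobolev}}
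Near $\cone$ the constant in Theorem~\ref{thm:korn} deteriorates. There, \eqref{LH} controls the radial direction instead.

\begin{lemma}\label{lem:radial}
Assume in addition \eqref{LH}. If $\vartheta(A)<\kappa/2$, then
\begin{align*}
E(A)^{1-\mu}d(z,A)\leq C\big(F_{A}(z)+\vartheta(A)^{2}d(z,A)\big)\qquad\text{for all }z\in\M,
\end{align*}
with $C$ independent of $z$ and $A$.
\end{lemma}
\begin{proof}
Write $f:=F_{A}$, $\vartheta:=\vartheta(A)$, $M:=E(A)>2$ and $t:=E(z)-M$. By \eqref{F3}, $f\geq\ell E_{A}\geq0$. For $y,h\in\M$ we have $f(y+h)+f(y-h)-2f(y)=F_{y}(y+h)+F_{y}(y-h)$. So Lemma~\ref{lem:V}(b) gives
\begin{align}\label{eq:shift}
f(y+h)\leq2f(y)+12\Lambda|h|^{2}/E(y).
\end{align}
We move from $z$ to a rank-one line through $A$ in three steps.

First let $z_{1}:=E(z)A/M$. By Lemma~\ref{lem:V}(c), $|z_{1}-z|^{2}\leq2E(z)E_{A}(z)$. With \eqref{eq:shift}, this yields
\begin{align}\label{eq:z1}
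f(z_{1})+d(z_{1},z)\leq Cf(z).
\end{align}
Next let $z_{2}:=\frac12(A+z_{1})=sA$, where $s=(M+E(z))/(2M)\geq\frac12$. Then $E(z_{2})\geq\frac12\max\{s,1\}M$. Consequently $E(z_{2})\geq(M+|t|)/8$ and $\vartheta(z_{2})\leq2\vartheta<\kappa$. By \eqref{F3}, $f$ lies above its tangent plane at $z_{2}$. As $f(A)=0$, we get $f(z_{2})\leq\frac12f(z_{1})$.

Lastly take $e$ from Lemma~\ref{lem:V}(d) and put $z_{3}:=A+\frac{t}{2}e$. Since $z_{2}=A+\frac{t}{2}A/M$, we have $|z_{3}-z_{2}|\leq\vartheta|t|$. Thus \eqref{eq:shift} and \eqref{eq:z1} give
\begin{align*}
f(z_{3})\leq Cf(z)+C\vartheta^{2}\phi_{M}(|t|).
\end{align*}
On the other hand, let $\tau:=|t|/2$. By \eqref{LH} and Taylor's formula,
\begin{align*}
f(z_{3})\geq\lambda\int_{0}^{\tau}\frac{\tau-a}{(M+a)^{\mu}}\dif a\geq\frac{\lambda\,\tau\min\{\tau,M\}}{4(2M)^{\mu}}\geq C^{-1}M^{1-\mu}\phi_{M}(|t|).
\end{align*}
Now $|z_{1}-A|\leq|t|\leq|z-A|$. Hence $\phi_{M}(|t|)\leq d(z,A)$, while Lemma~\ref{lem:V}(a) and \eqref{eq:z1} give $d(z,A)\leq Cf(z)+c\,\phi_{M}(|t|)$. These inequalities together prove the lemma.
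\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
Choose $U$ and $\zeta$ as in the corresponding part of Lemma~\ref{lem:compare}. Then \eqref{eq:compare} and \eqref{eq:decay} hold.

\emph{Step 1. Decay of $I$.} Consider a ball $B(x,r)$ and put $A=(Du)_{B(x,r)}$. If $\vartheta(A)\geq\kappa/2$, then $I+|J_{F}|\leq CJ$ by Theorem~\ref{thm:korn} and Lemma~\ref{lem:V}(b). If $\vartheta(A)<\kappa/2$, we integrate Lemma~\ref{lem:radial} and use $\vartheta(A)^{2}I\leq cJ$. Thus, with suitable constants $C_{1}$ and $C_{2}$, in both cases
\begin{align*}
E(A)^{1-\mu}I(x,r)\leq C_{1}J_{F}(x,r)+C_{2}J(x,r).
\end{align*}
On the support of $\zeta$ we have $E(A)\leq Cr^{-n}$, because $Du$ is locally a finite measure. So \eqref{eq:compare} and \eqref{eq:decay} give
\begin{align}\label{eq:Idecay}
\int\zeta(x)I(x,r)\dif x\leq Cr^{2s},\qquad2s:=\theta-n(\mu-1)>0.
\end{align}

\emph{Step 2. The singular part.} The left-hand side of \eqref{eq:Idecay} is at least $\int S_{r}\zeta\dif|D^{s}u|$. Letting $r\searrow0$, we find $D^{s}u=0$ on $\{\zeta>0\}$.

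\emph{Step 3. The Nikolski\u{\i} estimate.} Put $W:=V(\nabla u)$, and let $K$ be a compact subset of the interior of $\{\zeta=1\}$. For small $h$ let $r:=2|h|$. If $y\in K$ and $x\in B(y,r/2)$, then $y$ and $y+h$ lie in $B(x,r)$, and
\begin{align*}
|W(y+h)-W(y)|^{2}\leq c\,d\big(\nabla u(y+h),S_{r}Du(x)\big)+c\,d\big(\nabla u(y),S_{r}Du(x)\big).
\end{align*}
We average over $x$, integrate over $y$ and use \eqref{eq:Idecay} to obtain
\begin{align*}
\int_{K}|W(y+h)-W(y)|^{2}\dif y\leq C|h|^{2s}.
\end{align*}
So $W$ lies locally in the Nikolski\u{\i} space $\mathrm{B}^{s}_{2,\infty}$, which embeds into $\lebe^{p}_{\locc}$ for $p<2n/(n-2s)$; see \cite[Sec.~2.7.1]{Triebel}. Since $|V(z)|^{2}\geq|z|-1$, the gradient $\nabla u$ is locally in $\lebe^{q}$ on the interior of $\{\zeta=1\}$ for every $q<n/(n-2s)=n/(n\mu-\theta)$.

This proves (a). In case (b) we have shown $u\in\sobo^{1,q}(\R^{n};\R^{N})$. Also $u_{0}\in\sobo^{1,q}$, as $q<n/(n-1)$. The difference $u-u_{0}$ vanishes outside the Lipschitz domain $\Omega$, and so it belongs to $\sobo_{0}^{1,q}(\Omega;\R^{N})$.
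\end{proof}

\subsection{Proof of Theorem~\ref{thm:dim} and Corollary~\ref{cor:smooth}}
\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Take $\zeta$ as in Lemma~\ref{lem:compare}(a). It suffices to bound the dimension of $\Sigma_{u}\cap K$, where $K:=B(x_{0},R_{0}/2)$. Put $\beta:=\theta/2$ and $r_{k}:=2^{-k}$.

\emph{Step 1. Points of slow decay.} For large $k$ let $Z_{k}:=\{x\in K\colon J(x,r_{k})>r_{k}^{\beta}\}$. If $x\in Z_{k}$ and $|y-x|<r_{k}$, then $J(y,2r_{k})\geq2^{-n}r_{k}^{\beta}$ by \eqref{eq:mono}. By \eqref{eq:decay}, the $r_{k}$-neighbourhood of $Z_{k}$ has measure at most $Cr_{k}^{\beta}$. Hence $Z_{k}$ is covered by $Cr_{k}^{\beta-n}$ balls of radius $2r_{k}$. It follows that $Z:=\limsup_{k}Z_{k}$ has dimension at most $n-\beta$.

\emph{Step 2. The remaining points.} Let $x\in K\setminus Z$, and put $A_{k}:=(Du)_{B(x,r_{k})}$ and $a_{k}:=E(A_{k})^{-1/2}$. For large $k$, Lemma~\ref{lem:V}(c) and \eqref{eq:mono} give
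\begin{align*}
a_{k+1}^{-2}|a_{k+1}^{2}-a_{k}^{2}|^{2}\leq E(A_{k+1})|\nu(A_{k+1})-\nu(A_{k})|^{2}=2E_{A_{k}}(A_{k+1})\leq2^{n+1}r_{k}^{\beta}.
\end{align*}
Therefore $|a_{k+1}-a_{k}|\leq c\,r_{k}^{\beta/2}$. So $a_{k}$ converges to some $a\geq0$, with $|a_{k}-a|\leq Cr_{k}^{\beta/2}$ for large $k$.

Suppose that $a>0$. Then $(A_{k})$ is bounded and $\vartheta(A_{k})$ is bounded away from zero. Theorem~\ref{thm:korn} gives $I(x,r_{k})\to0$, and Jensen's inequality gives $\fint_{B(x,r_{k})}|Du-A_{k}|\to0$. By Lemma~\ref{lem:epsreg}, $x\notin\Sigma_{u}$.

If instead $a=0$, then $E(A_{k})\geq C^{-1}r_{k}^{-\beta}$ for large $k$, and so
\begin{align*}
\limsup_{r\searrow0}r^{\beta-n}|Du|(B(x,r))>0.
\end{align*}
The set of such points is $\sigma$-finite with respect to $\mathcal{H}^{n-\beta}$, by \cite[Thm.~2.56]{AFP}. Together with Step~1, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
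The homogeneity of $\widetilde{F}$ gives \eqref{F1}, and Proposition~\ref{prop:auto} gives \eqref{F3}. Let $\theta$ be the resulting exponent. Then (a) is Theorem~\ref{thm:dim}.

For (b), note that $F+\Phi$ satisfies \eqref{F1}--\eqref{F3} and \eqref{LH}, with a larger $\Lambda$. Its minimisers satisfy \eqref{eq:compare} for $F+\Phi$. Since $J_{\Phi}\geq0$, they also satisfy \eqref{eq:compare} for $F$. Proposition~\ref{prop:decay} therefore gives \eqref{eq:decay} with the exponent $\theta$ of $F$. The proof of Theorem~\ref{thm:sobolev} now applies to $F+\Phi$ with this exponent.
\end{proof}

\section{Appendix}
\subsection{Non-convex Examples}\label{sec:examples}
Let $R\in\hold^{\infty}(\M)$ satisfy \eqref{F1} and vanish on $\nbh_{2\kappa}$. We claim that, for small $\varepsilon>0$, the integrand $F:=E+\varepsilon R$ satisfies \eqref{F2} and \eqref{F3} with $\ell=\frac12$.

If $\vartheta(A)\geq\kappa$, then $\frac12E+\varepsilon R$ is quasiconvex at $A$, by Lemma~\ref{lem:V}(b) and Theorem~\ref{thm:korn} applied to $Ax+\psi(x)$. If $\vartheta(A)<\kappa$, then $R_{A}=R$. Wherever $R(z)\neq0$ we have $\vartheta(z)\geq2\kappa$, and so $E_{A}(z)\geq\kappa^{2}E(z)/4$ by Lemma~\ref{lem:V}(c). Thus $\frac12E_{A}+\varepsilon R_{A}\geq0$, which proves the claim.

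To be specific, fix a unit matrix $e_{0}\notin\cone$. Let $\chi$ be a smooth cut-off that equals one near $(0,e_{0})$ and is supported in a small neighbourhood of this point. Then we may take
\begin{align*}
F(z)=E(z)\big(1+\varepsilon\chi(\nu(z))\sin\log E(z)\big).
\end{align*}
The quotient $F(te_{0})/t$ has no limit as $t\to\infty$. So $F$ is non-convex outside every compact set, and the same is true of $F+\Phi$ for every convex $\mu$-elliptic $\Phi$. Such $\Phi$ exist for all $1<\mu\leq3$, for instance $\Phi(z)=\int_{0}^{|z|}\int_{0}^{s}(1+t^{2})^{-\mu/2}\dif t\dif s$. Adding a small multiple of $\Phi$ achieves \eqref{LH}, keeps $\ell$ and $\kappa$, and at most doubles $\Lambda$. Hence the hypotheses of Theorem~\ref{thm:sobolev} are met by such integrands.

For Corollary~\ref{cor:smooth}, take $R(z)=M\psi(z/M)$, where $\psi$ is a smooth bump supported near $e_{0}$ with $\langle\psi''(e_{0})e_{0},e_{0}\rangle=-1$. Here $\varepsilon$ can be chosen independently of $M\geq1$. At $Me_{0}$, the second derivative of $F$ in direction $e_{0}$ is at most $M^{-3}-\varepsilon/M$, which is negative for large $M$.

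\subsection{Proofs of Auxiliary Results}
\begin{proof}[Proof of Proposition~\ref{prop:auto}]
Let $H:=F-\ell E$. Diminishing $\ell$ preserves \eqref{F2}.

Ad (a). We may assume $\kappa\leq1$. Let $\vartheta(A)<\kappa/12$ and $M=E(A)$, take $e$ from Lemma~\ref{lem:V}(d), and put $p:=(0,e)$. The set
\begin{align*}
\mathcal{U}:=\{z\colon|\nu(z)-p|<\kappa/2\}=\{z\colon\langle e,z\rangle>(1-\kappa^{2}/8)E(z)\}
\end{align*}
is convex and contained in $\nbh_{\kappa}$. It contains $A$, as $|\nu(A)-p|\leq3\vartheta(A)<\kappa/4$. Hence $H_{A}\geq0$ on $\mathcal{U}$.

Now let $z\notin\mathcal{U}$. Then $E_{A}(z)\geq\kappa^{2}E(z)/32$, and $z+te\in\mathcal{U}$ for $t:=5E(z)/\kappa$. The function $s\mapsto H(z+se)$ is convex with asymptotic slope $H^{\infty}(e)$. Therefore
\begin{align*}
H_{A}(z)\geq H_{A}(z+te)-t\sigma(A)\geq-t\sigma(A),\qquad\sigma(A):=H^{\infty}(e)-\langle H'(A),e\rangle\geq0.
\end{align*}
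By convexity along $e$ once more,
\begin{align*}
\langle H'(A),e\rangle\geq\frac{H(A)-H(A-Me)}{M}\geq\frac{H(Me)-H(0)}{M}-8\Lambda\vartheta(A).
\end{align*}
The last quotients are equi-Lipschitz in $e$. So, as $M\to\infty$, they converge to $H^{\infty}(e)$ uniformly over unit matrices $e\in\cone$. Since $M\geq1/\vartheta(A)$, it follows that $\sigma(A)\to0$ as $\vartheta(A)\to0$. Thus $H_{A}+\frac{\ell}{2}E_{A}\geq0$ on $\M$ once $\vartheta(A)$ is small. This is \eqref{F3} with $\ell/2$.

Ad (b). Let $p=(0,e)$, where $e\in\cone$ and $|e|=1$, and let $P=(1,z)$ with $z\in\M$. The Hessian of the $1$-homogeneous function $\widetilde{H}$ is $(-1)$-homogeneous and annihilates its base point. Hence, for $s>0$,
\begin{align*}
0\leq s^{3}\langle H''(z+se)e,e\rangle=s\langle\widetilde{H}''(P+sp)P,P\rangle=\langle\widetilde{H}''(p+P/s)P,P\rangle.
\end{align*}
Let $s\to\infty$. The multiples of such $P$ are dense in $\R\times\M$, so $\widetilde{H}''(p)\geq0$.

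For $A\in\nbh_{\kappa}$, the vector $\nu(A)$ lies within $3\kappa$ of the compact set of these points $p$. By uniform continuity, $\widetilde{H}''(\nu(A))\geq-\ell/2$ if $\kappa$ is small. This form annihilates $\nu(A)$, and $\widetilde{E}''(\nu(A))$ is the orthogonal projection onto $\nu(A)^{\perp}$. Thus $H''+\frac{\ell}{2}E''\geq0$ on $\nbh_{\kappa}$, and (a) applies with $\ell/2$.
\end{proof}

We end with the standard fact used in Lemma~\ref{lem:compare}(b).

\begin{lemma}\label{lem:field}
There is $\Xi\in\hold_{c}^{\infty}(\R^{n};\R^{n})$ such that, for all small $r>0$, the ball $B(y+r\Xi(y),r)$ is disjoint from $\Omega$ for every $y\notin\Omega$.
\end{lemma}
\begin{proof}
For $x\in\partial\Omega$, let $K(x)$ consist of those $\xi$ for which there is $\varepsilon>0$ such that $y+t\xi'\notin\Omega$ whenever $y\in B(x,\varepsilon)\setminus\Omega$, $|\xi'-\xi|<\varepsilon$ and $0<t<\varepsilon$. The local graph representation shows that $K(x)\neq\emptyset$. This set is stable under sums and positive multiples, and each of its elements belongs to $K(x')$ for all $x'\in\partial\Omega$ near $x$. A partition of unity therefore gives $\Xi_{0}\in\hold_{c}^{\infty}$ with $\Xi_{0}(x)\in K(x)$ on $\partial\Omega$.

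By compactness, there is $\varepsilon>0$ such that $B(y+t\Xi_{0}(y),\varepsilon t)$ misses $\Omega$ for all $0<t<\varepsilon$ and all $y\notin\Omega$ within distance $\varepsilon$ of $\partial\Omega$. For the other $y\notin\Omega$ this holds once $t$ is small. Take $\Xi:=\Xi_{0}/\varepsilon$.
\end{proof}

\end{document}
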